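\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amsfonts, stmaryrd}

\def\FF{\mathbb{F}}
\def\HH{\mathbb{H}}
\def\NN{\mathbb{N}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\cG{\mathcal{G}}
\def\cI{\mathcal{I}}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\fm{\mathfrak{m}}
\def\Kb{\breve{K}}
\def\fp{\frac{1}{p}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Ramification Groups and Generalized Power Series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
A theorem of Abrashkin describes the ramification filtration on the Galois
group of the maximal $p$-extension of $\FF_q((t))$ modulo $p$-th commutators.
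Using generalized power series and the base $p$ digits of their exponents,
we describe the filtration on the whole group, for every prime $p$.
We deduce a description for finite extensions of $\QQ_p$.
\end{abstract}

\section{Introduction}

Fix a prime power $q = p^f$, put $K = \FF_q((t))$, and let $G$ be the Galois
group of the maximal $p$-extension $K(p)$ of $K$. This is a free pro-$p$ group
of countable rank, whatever the value of $f$. The arithmetic of $K$ is carried
by the filtration of $G$ by its ramification subgroups $G^u$.
The problem of describing this filtration explicitly goes back to
Shafarevich; see the introduction to \cite{ab-forms} for its history.

Class field theory solves the problem modulo commutators. Abrashkin
\cite{ab1, ab3} (see also \cite{ab-def}) solved it modulo $p$-th commutators,
and later treated $p$-adic fields containing enough roots of unity
\cite{ab-mixed}. His description rests on the Campbell--Hausdorff formula,
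which confines it to nilpotency class less than $p$. Outside that range the
known results concern particular groups. Notably, Imai \cite{imai} computes
the breaks of extensions whose group consists of the $n \times n$
unitriangular matrices over $\FF_p$ for $n \leq p+2$, and leaves open the case
of larger $n$ and of other groups.

All extensions of $K$ can be found inside the field of Hahn's generalized
power series, which are sums $\sum x_i t^i$ over well-ordered sets of
rationals. Kedlaya \cite{ked} (see also \cite{ked2}) showed that the series
algebraic over $\FF_q(t)$ are governed by finite automata reading the base $p$
digits of the exponents. His argument writes an algebraic series as a
combination of series of bounded support, with ordinary power series as
coefficients, and relates the pieces by Frobenius-semilinear equations.

In this paper we use that point of view to describe the ramification
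filtration on all of $G$. The series of bounded support supply coordinates on
the group, and a single digit of the exponent detects the ramification.

Let $k = \overline{\FF}_p$, and let
$\Lambda = k\llbracket G \rrbracket = \varprojlim k[G/N]$ be the completed
group algebra. Let $\sigma$ be its automorphism raising coefficients to the
$p$-th power, and $\Delta$ its coproduct, so that
\[
G = \{x \in \Lambda : x \neq 0,\ \Delta(x) = x \otimes x\}.
\]
Write $\NN'$ for the set of positive integers prime to $p$. Given elements
$D_{a,n}$ for $a \in \NN'$ and $n \in \ZZ$, and given $\gamma \geq 0$ in
$\ZZ[\fp]$, put
\begin{align}
T_\gamma &= \sum_{\substack{a_1p^{n_1} + \cdots + a_rp^{n_r} = \gamma \\
n_1 > \cdots > n_r}} D_{a_1,n_1} \cdots D_{a_r,n_r}, \label{eq:T} \\
F_\gamma &= \sum_{\substack{\gamma_1 + \cdots + \gamma_r = \gamma \\
r \geq 1,\ \gamma_i > 0}} (-1)^{r-1} \lfloor \gamma_r \rfloor\,
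T_{\gamma_1} \cdots T_{\gamma_r}. \label{eq:F}
\end{align}
Here $T_0 = 1$, and the first sum is finite because $n_r$ must be the
$p$-adic valuation of $\gamma$. In characteristic $p$, the factor
$\lfloor \gamma_r \rfloor$ is the digit of $\gamma_r$ just to the left of the
radix point. Our main result is the following.

\begin{theorem} \label{thm:main}
There exist $\Phi \in G$ and elements $D_{a,n}$ of the augmentation ideal of
$\Lambda$, with $D_{a,n+1} = \sigma(D_{a,n})$ and
$D_{a,n+f} = \Phi^{-1} D_{a,n} \Phi$, for which the following hold (all sums
being convergent).
\begin{enumerate}
\item[(a)] $\Lambda$ is the ring of noncommutative power series over $k$ in
$\Phi - 1$ and the $D_{a,n}$ with $a \in \NN'$ and $0 \leq n < f$.
\item[(b)] The coproduct is determined by
\[
\Delta(\Phi) = \Phi \otimes \Phi, \qquad
\Delta(T_\gamma) = \sum_{\alpha + \beta = \gamma} T_\alpha \otimes T_\beta.
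\]
\item[(c)] For real $u > 0$, the kernel of
$\Lambda \to k\llbracket G/G^u \rrbracket$ is the closed two-sided ideal
$\fa_u$ generated by the $\sigma^n(F_\gamma)$ with $\gamma \geq u$ and
$0 \leq n < f$. In particular, $G^u = G \cap (1 + \fa_u)$.
\end{enumerate}
\end{theorem}

Thus the filtered group $G$ is given by formulas in which no field extension
appears. At the end of Section~\ref{sec:proof} we also construct free
generators of $G$, by a recursion rather than in closed form, and express the
$F_\gamma$ in terms of them. The shape of the answer is modeled on
Abrashkin's: he too has variables $D_{a,n}$ and ideal generators indexed by
rational numbers, which in \cite{ab-forms} he obtains from a connection.

We obtain ours from the operator
\[
\delta\Big(\sum_\gamma x_\gamma t^{-\gamma}\Big)
= \sum_\gamma \lfloor \gamma \rfloor\, x_\gamma t^{-\gamma}
\]
on generalized power series, through a criterion which is not restricted to
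$p$-extensions. In it $k$ may be any algebraically closed field of
characteristic $p$. We write $\cI$ for the absolute Galois group of
$\Kb = k((t))$, and $\varphi$ for the $p$-th power map; both $\varphi$ and
$\delta$ act on the second factor of a tensor product over $\FF_p$.

\begin{theorem} \label{thm:break}
Let $R$ be a finite $\FF_p$-algebra and $\rho: \cI \to R^\times$ a continuous
homomorphism. Let $Y$ be a unit of $R \otimes \Kb^{\mathrm{sep}}$ such that
$g(Y) = Y\rho(g)$ for all $g \in \cI$, and put
\[
\Omega = \varphi(Y)^{-1}\, \delta(\varphi(Y)).
\]
Then for $u > 0$, the homomorphism $\rho$ is trivial on $\cI^u$ if and only if
$\Omega$ has no term $t^{-\gamma}$ with $\gamma \geq u$.
\end{theorem}

For $R$ a matrix algebra, this gives the highest break of any wildly ramified
extension defined by a matrix equation $\varphi(Y) = AY$: it is the order of
the pole of $\Omega$. For example, if $a \in \NN'$, then
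$y = \sum_{n \geq 1} t^{-a/p^n}$ solves $y^p - y = t^{-a}$, and
$\delta(y^p) = at^{-a} + \lfloor a/p \rfloor t^{-a/p} + \cdots$ displays the
break $a$. We also obtain a substitute for the Hasse--Arf theorem in every
nilpotency class.

\begin{cor} \label{cor:digits}
Given $p$, $c$ and $u$, there is a constant $s$ with the following property.
If $k_0$ is a perfect field of characteristic $p$, then every upper break
$b \in (0,u]$ of a finite Galois $p$-extension of $k_0((t))$ of nilpotency
class at most $c$ has base $p$ digit sum at most $s$. In particular, these
breaks contain no infinite strictly increasing sequence.
\end{cor}

Finite extensions of $\QQ_p$ are treated in Theorem~\ref{thm:mixed}. There the
Galois group appears as a group of automorphisms of $\Lambda$ cut out by one
explicit equation, and its filtration is read off from the ideals $\fa_u$.

\section{Definitions}

From now on $k$ is an algebraically closed field of characteristic $p$, equal
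to $\overline{\FF}_p$ whenever $K$, $G$ or $\Lambda$ is under discussion.
The field $\HH = k((t^{\QQ}))$ of generalized power series is algebraically
closed \cite{poonen}, and we take all algebraic extensions of $K$ and $\Kb$
inside it. For $x \in \HH$, let $v(x)$ be the least exponent in $x$, and let
$[x] \in \Kb$ be the sum of the terms of $x$ with integer exponents.
Let $\partial$ be the derivation $-t\,d/dt$ of $\Kb$, extended uniquely to
$\Kb^{\mathrm{sep}}$. For $c \in \Kb$ and $x \in \HH$, one checks term by term
that
\begin{equation} \label{eq:rules}
[cx] = c[x], \qquad \delta(cx) = \partial(c)x + c\,\delta(x), \qquad
v(\delta x) \geq v(x).
\end{equation}

Ramification groups are numbered as in \cite[Chapter IV]{serre}. Thus if a
finite Galois group $\Gamma$ has highest upper break $b$, then $\Gamma^u = 1$
exactly when $u > b$. For $u>0$, the restriction map $\cI \to G$ carries
$\cI^u$ onto $G^u$.

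Let $R$ be a finite associative $\FF_p$-algebra with identity. We view
elements of $R \otimes \HH$ as series with coefficients in $R \otimes k$.
The above operators, and all field automorphisms, act through the second
factor. The fixed ring of $\varphi$ is $R$, and we write $\sigma$ for the
restriction of $\varphi$ to $R \otimes k$. We call an element $Y$ as in
Theorem~\ref{thm:break} a \emph{solution} for $\rho$, and say that it is
\emph{normalized} if $[Y] = 1$. Any two solutions differ by left
multiplication by a unit of $R \otimes \Kb$, and for any solution the element
$\varphi(Y)Y^{-1}$ lies in $R \otimes \Kb$.

Finally, a \emph{noncommutative power series} is an arbitrary formal linear
combination of words in the variables; such series carry the topology of
coefficientwise convergence.

\section{Proof of the Theorems} \label{sec:proof}

By (\ref{eq:rules}), the difference $\delta - \partial$ is $\Kb$-linear, so on
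a finite Galois extension it is a linear combination of automorphisms. The
following lemma, on which everything else rests, says that the coefficients
record the lower ramification numbers.

\begin{lemma} \label{lem:key}
Let $L/\Kb$ be a finite Galois extension with group $\Gamma$ and uniformizer
$\pi$. For $g \neq 1$ put $w_g = g(\pi)/\pi - 1$, and let
$d = \sum_{g \neq 1} v(w_g)$. Then $v(\partial\pi/\pi) = -d$, and there exist
$c_g \in \HH$ such that
\[
\delta x - \partial x = \sum_{g \neq 1} c_g\,(g(x) - x) \quad (x \in L),
\qquad
v\Big(c_g - \frac{\partial \pi}{\pi} \cdot \frac{\eta_g}{w_g}\Big) \geq -d.
\]
Here $\eta_g \in L$ has valuation $0$, and $v(\eta_g - 1) > 0$ if
$v(w_g) > 0$.
\end{lemma}
\begin{proof}
Let $P(X) = X^e + \sum_{j<e} P_j X^j$ be the minimal polynomial of $\pi$; it
is an Eisenstein polynomial, and $v(\pi) = 1/e$. We have
$v(P'(\pi)) = d + (e-1)/e$. Differentiating $P(\pi) = 0$ gives
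\[
P'(\pi)\,\partial\pi = -\sum_{j<e} \partial(P_j)\pi^j.
\]
The term with $j=0$ has valuation $1$ and the others have larger valuation.
Hence $v(\partial\pi/\pi) = -d$.

For $g \in \Gamma$, form the Lagrange polynomial
\[
Q_g(X) = \frac{P(X)}{(X - g\pi)P'(g\pi)} = \sum_{j<e} Q_{g,j}X^j,
\]
and put $c_g = \sum_j Q_{g,j}\,(\delta - \partial)(\pi^j)$. Since
$X^m = \sum_g (g\pi)^m Q_g(X)$ for $0 \leq m < e$, the $\Kb$-linear maps
$\delta - \partial$ and $\sum_g c_g g$ agree on $1, \pi, \dots, \pi^{e-1}$,
hence on $L$. Evaluating at $1$ gives $\sum_g c_g = 0$, and the first formula
follows.

The coefficient of $X^j$ in $P(X)/(X - g\pi)$ has valuation at least
$(e-1-j)/e$, so $v(Q_{g,j}) \geq -d - j/e$. By (\ref{eq:rules}), the
contribution of $\delta$ to $c_g$ therefore has valuation at least $-d$.
For $g \neq 1$, the contribution of $\partial$ is
\[
-Q_g'(\pi)\,\partial\pi
= \frac{\partial\pi}{g\pi - \pi} \cdot \frac{P'(\pi)}{g(P'(\pi))}.
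\]
So we take $\eta_g = P'(\pi)/g(P'(\pi))$. The last assertion holds because
$v(w_g) > 0$ implies $v(g(x)/x - 1) > 0$ for every $x \in L^\times$.
\end{proof}

We need one more lemma to rule out cancellation among the largest of the
$c_g$.

\begin{lemma} \label{lem:sum}
Let $W$ be a finite additive subgroup of $k$, and $\chi: W \to \FF_p$ a
nonzero homomorphism. Then
$\sum_{w \in W \setminus \{0\}} \chi(w)/w \neq 0$.
\end{lemma}
\begin{proof}
The polynomial $\prod_{w \in \ker \chi}(X - w)$ is additive and separable, and
a nonzero scalar multiple $P$ of it agrees with $\chi$ on $W$. For
$j \in \FF_p^\times$, the roots of $P - j$ are the elements of $\chi^{-1}(j)$,
so their reciprocals add up to $P'(0)/j$. The sum in question is therefore
$(p-1)P'(0)$, which is nonzero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:break}]
Let $L$ be the fixed field of $\ker \rho$, so that $Y \in R \otimes L$ and
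$\rho$ is injective on $\Gamma = \Gal(L/\Kb)$. The element $\varphi(Y)$ is
again a solution, and it is killed by $\partial$. Lemma~\ref{lem:key} thus
gives
\[
\Omega = \sum_{g \neq 1} (\rho(g) - 1) \otimes c_g.
\]
If $L/\Kb$ is tame, then $d = 0$ and all $v(c_g) \geq 0$, so both conditions
of the theorem hold for every $u > 0$.

Otherwise, let $m > 0$ be the largest of the $v(w_g)$, and put $e = |\Gamma|$.
The last nontrivial lower ramification group is $H = \Gamma_{em}$, and the
highest upper break is
\[
b = \frac{1}{e} \sum_{j=1}^{em} |\Gamma_j|
= \frac{1}{e}\Big(em + \sum_{g \neq 1} e\,v(w_g)\Big) = m + d.
\]
We must show that the least exponent in $\Omega$ is $-b$. For $g \in H$, let
$\omega(g)$ be the coefficient of $t^m$ in $g(\pi)/\pi - 1$; then
$\omega: H \to k$ is an injective homomorphism \cite[IV.2]{serre}.
By Lemma~\ref{lem:key}, no exponent of $\Omega$ is less than $-b$, and the
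coefficient of $t^{-b}$ is the leading coefficient of $\partial\pi/\pi$ times
\[
\xi = \sum_{g \in H \setminus \{1\}} (\rho(g) - 1) \otimes \omega(g)^{-1}.
\]

Let $V \subset R$ be the span of the $\rho(g) - 1$ for $g \in H$. It is
nonzero, closed under multiplication, and nilpotent, since $H$ is a nontrivial
$p$-group. Hence there is a linear form $\lambda: R \to \FF_p$ which vanishes
on $V^2$ but not on $V$. The map $g \mapsto \lambda(\rho(g) - 1)$ is then a
nonzero homomorphism $H \to \FF_p$. By Lemma~\ref{lem:sum}, applied to
$W = \omega(H)$, we have $(\lambda \otimes 1)(\xi) \neq 0$. Thus $\xi \neq 0$.
\end{proof}

We next compute $\Omega$ for $p$-extensions. As in \cite{ked}, we split off
the ordinary power series from a solution and keep a series of bounded
support. The resulting normal form for $A$ is a known one; compare
\cite[\S 4]{imai} and \cite[\S 2]{ab-forms}.

\begin{lemma} \label{lem:normal}
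Let $J$ be a nilpotent two-sided ideal of $R$, and $\rho: \cI \to 1 + J$ a
continuous homomorphism. Then $\rho$ has a unique normalized solution $Y$, and
the following hold.
\begin{enumerate}
\item[(a)] We have $\varphi(Y) = AY$, where
$A = 1 + \sum_{a \in \NN'} D_a t^{-a}$ is a finite sum with
$D_a \in J \otimes k$.
\item[(b)] All exponents of $Y$ are nonpositive and lie in $\ZZ[\fp]$.
With $D_{a,n} = \sigma^n(D_a)$, the coefficient of $t^{-\gamma}$ in
$\varphi^N(Y)$ is the sum of the terms of (\ref{eq:T}) in which all
$n_i < N$. In particular, it equals $T_\gamma$ if $\gamma < p^N$.
\item[(c)] The sum (\ref{eq:F}) has finitely many nonzero terms, and
$\Omega = \sum_\gamma F_\gamma t^{-\gamma}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\rho$ factor through a finite group $\Gal(L/\Kb)$, and choose $z \in L$
of trace $1$. Then $Y' = \sum_g \rho(g)^{-1} \otimes g(z)$ is congruent to $1$
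modulo $J$, and is a solution. By (\ref{eq:rules}), $Y = [Y']^{-1}Y'$ is the
unique normalized solution. Put $A = \varphi(Y)Y^{-1}$; both $Y$ and $A$ are
congruent to $1$ modulo $J$.

Let $Y_+$ and $A_+$ be the sums of the terms of $Y$ and $A$ with positive
exponents. If both vanish modulo $J^m$, then $\varphi(Y) = AY$ gives
\[
\varphi(Y_+) \equiv A_+ + Y_+ \pmod{J^{m+1}}.
\]
Suppose $Y_+$ is nonzero modulo $J^{m+1}$. The least exponent of its reduction
is too small to occur on the left. It does not occur in $A_+$ either, because
it is not an integer. This is impossible, so $Y_+$ and $A_+$ vanish modulo
$J^{m+1}$; by induction they are zero. Moreover $A = [AY] = [\varphi(Y)]$, and
since $Y$ is normalized, no nonzero exponent of $\varphi(Y)$ lies in $p\ZZ$.
This proves (a).

Let $Y''$ be the part of $Y$ with exponents outside $\ZZ[\fp]$. Then
$\varphi(Y'') = AY''$, so $Y'' = Yc$ with $c \in R$; applying $[\,\cdot\,]$
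gives $c = 0$. Next, for $M$ large we have
\[
\varphi^N(Y) = \varphi^{N-1}(A)\,\varphi^{N-2}(A) \cdots
\varphi^{-M}(A)\,\varphi^{-M}(Y).
\]
The factors $\varphi^n(A) = 1 + \sum_a D_{a,n}t^{-ap^n}$ have exponents in
$p^{-M}\ZZ$, whereas $\varphi^{-M}(Y) - 1$ has no exponent there. So for
$\gamma \in p^{-M}\ZZ$ we may omit the last factor when computing the
coefficient of $t^{-\gamma}$. This proves (b).

For $N \geq 1$ we have $\varphi^N(Y) = C\varphi(Y)$ with
$C \in R \otimes k((t^p))$. Since $\partial C = 0$, it follows from
(\ref{eq:rules}) that
\[
\Omega = \varphi^N(Y)^{-1}\delta(\varphi^N(Y))
= \sum_{r \geq 1} (1 - \varphi^N(Y))^{r-1}\,\delta(\varphi^N(Y)).
\]
The sum over $r$ is finite because $J$ is nilpotent, and each coefficient of a
product of generalized power series is a finite sum. Taking $p^N > \gamma$ and
using (b), we obtain (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
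For each finite quotient $\Gamma$ of $G$, apply Lemma~\ref{lem:normal} to
$R = \FF_p[\Gamma]$, its augmentation ideal, and the natural map
$\rho: \cI \to \Gamma$. Normalized solutions are unique, so they are compatible
as $\Gamma$ varies. We obtain elements $D_{a,n}$ of the augmentation ideal
$\fm$ of $\Lambda$, which tend to $0$ as $a \to \infty$, and for which
(\ref{eq:F}) converges.

Let $\tau$ be the automorphism of $\HH$ raising all coefficients to the $q$-th
power. It fixes $K$, and we let $\Phi \in G$ be its restriction. (This lift of
Frobenius is also studied in \cite{efimov}.) The automorphism $\tau$
normalizes $\cI$, and $\rho(\tau^{-1}g\tau) = \Phi^{-1}\rho(g)\Phi$. Hence
$\Phi\,\tau(Y)\,\Phi^{-1}$ is a normalized solution, so that
\begin{equation} \label{eq:frob}
\tau(Y) = \Phi^{-1}Y\Phi.
\end{equation}
The same relation follows for $A$, giving
$D_{a,n+f} = \Phi^{-1}D_{a,n}\Phi$.

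We first prove (a). Since $G$ is a free pro-$p$ group, the Magnus isomorphism
makes $\Lambda$ a ring of noncommutative power series in some set of variables
\cite[Chapters 7 and 9]{koch}. Any family in $\fm$ which tends to $0$ and gives
a topological basis of $\fm/\overline{\fm^2}$ is then also a set of variables,
because the corresponding substitution is bijective on each graded piece. The
continuous dual of $\fm/\overline{\fm^2}$ is $\Hom(G,\FF_p) \otimes k$. By
Artin--Schreier theory, each $\chi \in \Hom(G,\FF_p)$ is given by
$\chi(g) = g(y) - y$, where
\[
y^p - y = c_0 + \sum_{a \in \NN'} c_a t^{-a} \qquad (c_0, c_a \in \FF_q),
\]
and $\chi \mapsto (\Tr c_0, (c_a)_a)$ is an isomorphism onto
$\FF_p \oplus \bigoplus_a \FF_q$. Explicitly,
\[
y = y_0 + \sum_a \sum_{n \geq 1} (c_at^{-a})^{1/p^n}, \qquad
y_0 \in k, \quad y_0^p - y_0 = c_0.
\]
Over $\FF_p[\epsilon]/(\epsilon^2)$, the normalized solution for
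$1 + \epsilon\chi$ is $1 + \epsilon(y - y_0)$. So $\chi$ pairs with $D_{a,n}$
to give $c_a^{p^n}$, and with $\Phi - 1$ to give $y_0^q - y_0 = \Tr c_0$.
The maps $c \mapsto c^{p^n}$ for $0 \leq n < f$ identify $\FF_q \otimes k$
with $k^f$. Our family is therefore dual to a basis of
$\Hom(G,\FF_p) \otimes k$, which proves (a).

We next prove (b), working in a finite quotient. Let $Y_1$ and $Y_2$ be the
images of $Y$ under the two inclusions $R \to R \otimes R$. Both $Y_1Y_2$ and
$\Delta(Y)$ are solutions for $g \mapsto \rho(g) \otimes \rho(g)$, and the
second is normalized. Hence
\[
Y_1Y_2 = [Y_1Y_2]\,\Delta(Y).
\]
By Lemma~\ref{lem:normal}(b), $[Y_1Y_2]$ is a polynomial in $t^{-1}$ with
constant term $1$. Applying $\varphi^N$ and comparing coefficients of
$t^{-\gamma}$ for $\gamma < p^N$ yields the formula for $\Delta(T_\gamma)$,
with finitely many nonzero terms. By (\ref{eq:T}), $T_{ap^n} - D_{a,n}$ is a
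polynomial in the $D_{a',n'}$ with $a' < a$. So every $D_{a,n}$ is a
polynomial in the $T_\gamma$, and the formulas determine $\Delta$.

Finally, we prove (c). Since $\sigma^f(F_\gamma) = \Phi^{-1}F_\gamma\Phi$, the
image of $\fa_u$ in $k[\Gamma]$ is stable under $\sigma$. It therefore equals
$\fb \otimes k$, where $\fb$ is the smallest ideal of $\FF_p[\Gamma]$ such that
$F_\gamma \in \fb \otimes k$ for all $\gamma \geq u$. Apply
Theorem~\ref{thm:break} and Lemma~\ref{lem:normal}(c) to the quotient rings of
$\FF_p[\Gamma]$. They show that an ideal has this last property if and only if
it contains $g - 1$ for all $g \in \Gamma^u$. Thus $\fb$ is the kernel of
$\FF_p[\Gamma] \to \FF_p[\Gamma/\Gamma^u]$. As $\fa_u$ is closed, passing to
the limit over $\Gamma$ proves (c).
\end{proof}

We now extract free generators of $G$. Choose $b_j \in k$ with $b_0 = 1$ and
$b_j^q - b_j = b_{j-1}$, and put
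\begin{equation} \label{eq:B}
B = \sum_{j \geq 0} b_j(\Phi - 1)^j, \qquad \text{so that} \quad
\sigma^f(B) = B\Phi.
\end{equation}
The elements $BD_{a,0}B^{-1}$ lie in $\FF_q\llbracket G \rrbracket$. Their
coordinates in a basis of $\FF_q$ over $\FF_p$, together with $\Phi - 1$, form
a set of variables $X_i$ for $\FF_p\llbracket G \rrbracket$, by the proof of
(a). For a word $w$ in the $X_i$, let $\xi_w(g)$ be the coefficient of $w$ in
$g \in G$. The $\xi_w$ form a basis of the ring of continuous functions
$G \to \FF_p$, whose multiplication table is dual to (b). Since
$\Delta(X_i) = X_i \otimes 1 + 1 \otimes X_i$ up to terms of higher degree,
this multiplication is the shuffle product modulo shorter words.

Radford \cite{radford} proved that the shuffle algebra over $\FF_p$ has a
basis consisting of the shuffle monomials, with exponents less than $p$, in
the words $l^{p^j}$; here $l$ is a Lyndon word, repeated $p^j$ times, and
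$j \geq 0$. Hence the functions $\xi_{l^{p^j}}$ are coordinates identifying the
space $G$ with a product of copies of $\FF_p$. Every other $\xi_w$ is a
polynomial in these, found by induction on the length of $w$. Let $x_i \in G$
be the element whose only nonzero coordinate is $\xi_{X_i}(x_i) = 1$. The
$x_i$ tend to $1$, and $x_i - 1$ has linear term $X_i$, so they freely
generate $G$. Inverting the substitution $X_i \mapsto x_i - 1$ expresses each
$F_\gamma$ as a power series in the $x_i - 1$.

\section{Proof of the Corollary}

Passing to the inertia subgroup and then to a quotient, we may assume that
$k_0 = k$ is algebraically closed and that $b$ is the highest break. Let
$\Gamma$ be the Galois group. By Artin--Schreier--Witt theory, a cyclic
extension of $\Kb$ of degree $p^M$ has highest break at least $p^{M-1}$. So the
abelianization of $\Gamma$, and with it each quotient of the lower central
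series $C_i(\Gamma)$, has exponent at most $pu$. Thus $\Gamma$ has exponent at
most $(pu)^c$.

Let $J$ be the augmentation ideal of $\FF_p[\Gamma]$. The formula of Jennings
and Lazard \cite[Chapters 11 and 12]{ddms} reads
\[
\Gamma \cap (1 + J^{n+1}) = \prod_{ip^j > n} C_i(\Gamma)^{p^j}.
\]
Hence for $n = \lceil c(pu)^c \rceil$, the group $\Gamma$ embeds in the units
of $R = \FF_p[\Gamma]/J^{n+1}$. In $R \otimes k$, Theorem~\ref{thm:break} and
Lemma~\ref{lem:normal} give $F_b \neq 0$, and $F_\gamma = 0$ for $\gamma > b$.

Computing $\Omega$ from $\varphi(Y)$ by Lemma~\ref{lem:normal}(b), we see that
$F_\gamma$ is a linear combination of monomials
$D_{a_1,n_1} \cdots D_{a_r,n_r}$ with all $n_i \leq 0$ and
$\sum a_ip^{n_i} = \gamma$. For $\gamma = a \in \NN'$, the only term with
$r=1$ is $aD_{a,0}$. So if $a > b$, then $D_{a,0}$ is a combination of
monomials with $r \geq 2$ and $\sum a_i \geq a$. For such a monomial and any
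$j \geq 1$,
\[
\sum_i \min(j, \lceil a_i/b \rceil) \geq \min(j+1, \lceil a/b \rceil).
\]
By induction on $j$, it follows that
$D_{a,0} \in J^{\min(j,\lceil a/b \rceil)} \otimes k$ for all $a$ and $j$.
(These weights are essentially those of \cite[\S 1]{ab-def}.) In particular
$D_{a,0} = 0$ for $a > nb$.

Since $F_b \neq 0$, we conclude that $b$ is a sum of at most $n$ numbers
$a_ip^{n_i}$ with $a_i \leq nu$. Digit sums are subadditive, so we may take
$s = n^2u$. The last assertion holds because the negatives of these sums lie in
a sum of $n$ well-ordered sets, which is well-ordered. This proves
Corollary~\ref{cor:digits}.

\section{Mixed Characteristic}

Let $E$ be a finite extension of $\QQ_p$ with residue field $\FF_q$, and let
$\cG$ be the Galois group of its maximal $p$-extension. As in \cite{ab-mixed},
we pass to characteristic $p$ by the field of norms. Fix a uniformizer
$\varpi$ of $E$, and let $E_\infty$ be the maximal $p$-subextension of the
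Lubin--Tate tower attached to $\varpi z + z^q$. The group
$U = \Gal(E_\infty/E)$ is the group of principal units of $E$. It acts on
$\FF_q((z))$ by the reductions of the Lubin--Tate endomorphisms, and hence on
$K = \FF_q((t))$, where $t = z^{q-1}$. Let $\psi$ be the function with
$\psi(n) = (q^n-1)/(q-1)$ for integers $n \geq 0$ which is linear in between.
The results of Fontaine and Wintenberger \cite[\S 3]{wint} specialize as
follows.

\begin{prop} \label{prop:norms}
The group $U$ acts faithfully on $K$, and $\cG$ is identified with the group of
automorphisms of $K(p)$ which extend elements of $U$. For $u > 0$, we have
\[
\cG^u \cap G = G^{\psi(u)}, \qquad
U^u = \{h \in U : v(h(t)/t - 1) \geq \psi(u)\}.
\]
\end{prop}

By Theorem~\ref{thm:main}, $\Aut(G)$ is the group of continuous $k$-algebra
automorphisms of the power series ring $\Lambda$ which respect the coproduct
given there. With $B$ as in (\ref{eq:B}), put
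\[
\tilde{A} = \sigma(B)\Big(1 + \sum_{a \in \NN'} D_{a,0}t^{-a}\Big)B^{-1}.
\]
Its coefficients are fixed by $\sigma^f$, so it lies in
$\Lambda_K = \varprojlim K[G/N]$. On this ring, $U$ and $\varphi$ act through
$K$, and $\Aut(G)$ acts through $G$. For $0 \leq u \leq 1$ the group $\cG^u$ is
just the inertia group, so we consider $u > 1$.

\begin{theorem} \label{thm:mixed}
Restriction to $K$ and conjugation on $G$ identify $\cG$ with the group of
pairs $(h,\theta) \in U \times \Aut(G)$ such that
\[
h\theta(\tilde{A}) = \varphi(C)\,\tilde{A}\,C^{-1}
\quad \text{for some } C \in \Lambda_K^\times.
\]
For $u > 1$, the subgroup $\cG^u$ consists of those pairs for which $\theta$
induces the identity on $\Lambda/\fa_{\psi(u)}$.
\end{theorem}
\begin{proof}
In each finite quotient $\Gamma = \Gal(L/K)$ of $G$, put $\tilde{Y} = BY$.
This is a solution, and $\tau(\tilde{Y}) = \tilde{Y}\Phi$ by (\ref{eq:frob}).
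If $z \in L$ has trace $1$ over $K$, then
$Y' = \sum_{g \in \Gamma} g^{-1} \otimes g(z)$ has the same two properties. So
$\tilde{Y}(Y')^{-1}$ is fixed by $\cI$ and $\tau$, and lies in $K[\Gamma]$. In
the limit we obtain a unit $\tilde{Y}$ of $\varprojlim K(p)[G/N]$ with
\[
g(\tilde{Y}) = \tilde{Y}g \quad (g \in G), \qquad
\varphi(\tilde{Y}) = \tilde{A}\tilde{Y}.
\]

Let $\tilde{h} \in \cG$ restrict to $h$, and put
$\theta(g) = \tilde{h}g\tilde{h}^{-1}$. Then $W = \tilde{h}\theta(\tilde{Y})$
also satisfies $g(W) = Wg$. Hence $W = C\tilde{Y}$ with
$C \in \Lambda_K^\times$, and computing $\varphi(W)W^{-1}$ gives the stated
equation. The pairs satisfying that equation form a group, namely the
stabilizer of the $\varphi$-conjugacy class of $\tilde{A}$. The map from $\cG$
to this group is injective because the free pro-$p$ group $G$ has trivial
center.

As $\cG$ maps onto $U$, for surjectivity it suffices to show that $\theta$ is
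inner whenever $(1,\theta)$ satisfies the equation. In that case
$c = (C\tilde{Y})^{-1}\theta(\tilde{Y})$ is fixed by $\varphi$, so it is a unit
of $\FF_p\llbracket G \rrbracket$. Letting $g \in G$ act on $K(p)$ gives
$c\,\theta(g) = gc$. We finish with an argument of Coleman \cite{coleman}. The
coefficients of $c$ in $\FF_p[\Gamma]$ have nonzero sum, and are constant on
the orbits of the action $x \mapsto gx\theta(g)^{-1}$ of $G$ on $\Gamma$. The
orbits have $p$-power size, so one of them is a fixed point. By compactness,
there is $x \in G$ with $\theta(g) = x^{-1}gx$ for all $g$.

Now put $w = \psi(u) > 1$. By Theorem~\ref{thm:main}(c), it remains to show
that $\cG^u$ is the set of elements acting trivially on $G/G^w$. One inclusion
follows from $[\cG^u, G] \subseteq \cG^u \cap G = G^w$.

For the other, we use the following consequence of local class field theory
\cite[XV.2]{serre}. Let $L \subset K(p)$ be finite over $K$, with uniformizer
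$\pi$ and $G_L = \Gal(K(p)/L)$. Suppose $\tilde{h} \in \cG$ preserves $L$ and
acts trivially on $G_L/G_L^{w'}$, where $w' > 1$. Then for each
$x \in L^\times$, the ratio $\tilde{h}(x)/x$ is a constant times a unit
congruent to $1$ modulo $\pi^{\lceil w' \rceil}$. Taking $x = 1 + a\pi$ for all
constants $a$ shows that $\tilde{h}$ fixes the residue field and that
$\tilde{h}(\pi)/\pi \equiv 1 \pmod{\pi}$. Taking $x = \pi$ then gives
$\tilde{h}(\pi)/\pi \equiv 1 \pmod{\pi^{\lceil w' \rceil}}$.

Suppose $\tilde{h}$ acts trivially on $G/G^w$. The case $L = K$ and
Proposition~\ref{prop:norms} show that its image lies in $U^u$. Since $\cG^u$
maps onto $U^u$, we may multiply by an element of $\cG^u$ and assume
$\tilde{h} \in G$. Let $L/K$ be any finite Galois extension in $K(p)$ fixed by
$G^w$, and let $w' = \psi_{L/K}(w) \geq w$ be the corresponding lower index, so
that $G_L^{w'} = G^w$. The previous paragraph shows that $\tilde{h}$ restricts
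to an element of $\Gal(L/K)_{w'} = \Gal(L/K)^w = 1$. Hence
$\tilde{h} \in G^w \subseteq \cG^u$, as required.
\end{proof}

\end{document}
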